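\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\def\R{\mathbb R}
\def\E{{\mathsf E}}
\def\P{{\mathsf P}}
\def\W{{\mathsf W}}
\def\F{{\mathcal F}}
\def\LL{{\mathcal L}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\Proof{\noindent\underline{Proof}\\}
\def\End{\hfill$\square$\medskip}
\newtheorem{defi}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]

\begin{document}

\title[Kyle's model with vanishing stage duration]{Limit of the equilibria of Kyle's insider trading model with vanishing stage duration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An insider trades against Gaussian noise in auctions held at the points of a partition of $[0,1]$. We show that, as the mesh vanishes, his profit and the law of the price process have limits which are the same for all sequences of equilibria. The number of assets and the flow of private information are arbitrary. The value of the assets is either bounded, or square integrable with a mild bound on the pricing rules. The limit is identified further when:\\
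1) the insider knows the value from the start (one obtains Back's prices),\\
2) he observes a finite Markov chain (one obtains a viscosity solution).\\
The argument replaces the game by a control problem in which no pricing rule appears.
\end{abstract}

\maketitle

\section{Introduction}

Since Kyle \cite{K}, informed trading has been modelled in two ways: orders are cleared either in finitely many auctions or in continuous time. The first model is a well defined game, but explicit solutions require Gaussian data and linear strategies. The second has been solved, within prescribed classes of pricing rules, for general distributions of the value (Back \cite{B}), for several assets (Back, Cocquemas, Ekren and Lioui \cite{BCEL}) and for particular flows of information (Back and Pedersen \cite{BP}, \c{C}etin and Danilova \cite{CD}).

The second model is meant to describe the first when auctions are frequent. Kyle proved this for his linear equilibria. Caldentey and Stacchetti \cite{CS} computed the limit of linear equilibria with a random deadline and Gaussian news. For other distributions, and for nonlinear equilibria, the question has to our knowledge remained open. The discrete equilibria themselves are poorly understood: see McLennan, Monteiro and Tourky \cite{MMT} on uniqueness with one auction, and K\"uhn and Lorenz \cite{KL} on existence with finitely supported data.

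We prove that profits and prices converge along every sequence of equilibria, with a rate. No restriction is needed when the value is bounded. Otherwise we require that prices, in the absence of informed orders, be $o(\delta^{-1/2})$ in $L^2$, where $\delta$ is the mesh.

As in the zero-sum games of Sorin \cite{S}, the continuous time data are fixed and only the partition varies. The game is replaced by an auxiliary problem whose state is the law of what is not observed. In the limit a random action counts only through its expectation. Here this means that an order with zero public expectation costs nothing, whatever the pricing rule. The proof then has two steps:\\
1) every equilibrium yields an almost optimal solution of the auxiliary problem,\\
2) all almost optimal solutions have almost the same prices.

The model is set up in Section 2. Section 3 contains the main result, Proposition \ref{main}. Section 4 treats Markov information through a recursive formula and a main equation, and shows that equilibria exist when orders are bounded. The uniqueness property behind step 2) is proved in Section 5.

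\section{Auctions along a partition}

\subsection{The game}$ $

The insider observes a c\`adl\`ag process $S=(S_t)_{t\in[0,1]}$ with values in a Polish space. The value $V\in\R^d$ of the $d$ assets is a Borel function of $S$.

A partition $\Pi=\{0=t_1<\dots<t_{N+1}=1\}$, with durations $\delta_n=t_{n+1}-t_n$ and mesh $\delta$, defines a game $G_\Pi$. At stage $n$ the insider submits an order $x_n\in X\subset\R^d$ and noise traders submit $z_n\sim\mathcal N(0,\delta_nI)$. The market sees the flow $y_n=x_n+z_n$. Public histories are $h_0=\varpi_0$ and $h_n=(h_{n-1},y_n,\varpi_n)$, where the $\varpi_n$ are uniform variables, which everybody is free to ignore.

A \emph{strategy} $x$ gives $x_n$ as a Borel function of $S_{[0,t_n]}$, $h_{n-1}$ and a private uniform variable $U$. The variables $S,U,z_n,\varpi_n$ are all independent. A \emph{pricing rule} $R$ gives the prices $p_n=R_n(h_n)$. The profit is
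$$
\gamma(x,R)=\sum_{n}k(t_n)\,\E[(V-p_n)\cdot x_n].
$$
The weight $k(t)$ is a discount factor, or the probability that the market is still open; Kyle takes $k=1$. A strategy is \emph{admissible} against $R$ if each $(V-p_n)\cdot x_n$ is integrable.

\begin{defi}
$R$ is Bayesian for $x$ if $p_n=\E[V|h_n]$ for all $n$ when $x$ is played. The pair $(x,R)$ is an $\eps$-equilibrium if moreover $x$ is admissible and no admissible strategy earns more than $\gamma(x,R)+\eps$. It is an equilibrium if $\eps=0$.
\end{defi}

\subsection{Hypotheses}$ $

Throughout the paper:\\
$V$ is square integrable,\\
$k$ is positive and Lipschitz on $[0,1]$,\\
$X$ is a Borel set containing a ball $\{|x|\le\rho\}$ with $\rho>0$, for instance $X=\R^d$.\\
Constants denoted by $C$ depend only on $d,k,\rho$ and $\|V\|_2$.

Let $\Lambda(R)=\max_n\|R_n(h_n)\|_2$, computed when the insider never trades. Back \cite{B} imposes an integrability condition of this kind in continuous time. The error terms will involve
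$$
\theta=\big((1+\Lambda)\sqrt\delta\,\big)^{1/4}.
$$
The noise has a positive density, so the laws of $h_n$ under all strategies are equivalent. Thus a Bayesian rule satisfies $\Lambda(R)\le\|V\|_\infty$, and \emph{for bounded $V$ one has $\theta=O(\delta^{1/8})$ in every equilibrium}. Kyle's linear equilibria also have $\Lambda$ bounded.

\subsection{The auxiliary problem}$ $

\begin{defi}
A signal is a probability space carrying a copy of $S$, a filtration $(\F_t)$ and a $d$-dimensional $\F$-Brownian motion $B$, such that for every $t$
\begin{equation}\label{causal}
\F_t\ \text{ and }\ S\ \text{ are conditionally independent given }S_{[0,t]}.
\end{equation}
Its price is $\pi_t=\E[V|\F_t]$ and its score is $J=\E[V\cdot\int_0^1k\,dB]$. The supremum of the scores is denoted by $\W$.
\end{defi}

A signal discloses the insider's information without anticipating it, while looking like pure noise. Condition (\ref{causal}) is the constraint of causal optimal transport, see Lassalle \cite{L}. We shall often use the bound
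\begin{equation}\label{CS}
\Big|\E\Big[V\cdot\int_0^1\varphi\,dB\Big]\Big|\le C\|\varphi\|_{L^2[0,1]}\qquad\text{for deterministic }\varphi .
\end{equation}
In particular $0\le\W\le C$.

\section{Arbitrary flow of information}

\subsection{Upper bound}$ $

\begin{pro}\label{up}$ $\\
Let $R$ be Bayesian for an admissible $x$. Then
\begin{equation}\label{loss}
\gamma(x,R)=\sum_nk(t_n)\E[p_n\cdot z_n].
\end{equation}
On an extension of the probability space there is a signal with $\pi_{t_{n+1}}=p_n$ for all $n$ and $|J-\gamma(x,R)|\le C\delta$.
\end{pro}
\Proof
The variable $(V-p_n)\cdot y_n$ is integrable. It has mean $0$ on each event $\{|y_n|\le a\}$, hence it has mean $0$. Since $x_n=y_n-z_n$ and $\E[V\cdot z_n]=0$, we get (\ref{loss}).

We now resample the noise. Using new independent uniform variables $U_n$, let $b_n$ be a function of $(h_n,U_n)$ such that $(h_n,b_n)$ has the law of $(h_n,z_n)$. As $z_n$ is independent of $h_{n-1}$, the variable $b_n$ has law $\mathcal N(0,\delta_nI)$ and is independent of $(h_{n-1},U_1,\dots,U_{n-1})$.

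Let $B$ have increment $b_n$ on $[t_n,t_{n+1}]$, interpolated by independent Brownian bridges. Put $\F_t=\sigma(h_{n-1},B_{[0,t]})$ for $t_n\le t<t_{n+1}$, and $\F_1=\sigma(h_N,B)$. The increments of $B$ on $[t_n,t_{n+1}]$ form a Brownian path independent of $\F_{t_n}$, so $B$ is an $\F$-Brownian motion. Condition (\ref{causal}) holds because $\F_t$ is generated by functions of $S_{[0,t]}$ and of variables independent of $S$.

The added variables are independent of the play. Hence $\pi_{t_{n+1}}=p_n$ and
$$
\E[V\cdot b_n]=\E[p_n\cdot b_n]=\E[p_n\cdot z_n].
$$
So $\gamma(x,R)=\E[V\cdot\sum_nk(t_n)b_n]$, and (\ref{CS}) concludes.
\End

\subsection{Lower bound}$ $

As in the direct approach of \cite[Section 3.2]{S}, we play in $G_\Pi$ a solution of the limit problem.

\begin{pro}\label{low}$ $\\
Given $\Pi$ and $\Lambda<\infty$, the insider has a strategy which is admissible and earns at least $\W-C\theta$ against every rule $R$ with $\Lambda(R)\le\Lambda$.
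\end{pro}
\Proof
We may assume $\theta$ small, since otherwise $x=0$ will do. Fix a signal with $J\ge\W-\theta$. Let $m=\lceil\theta^{-2}\rceil$ and $\tau=1/m$. Then $\theta^2/2\le\tau\le\theta^2$, and $\delta\le\theta^8$. We ignore the constraint $x_n\in X$ until step 4).

1) \emph{The strategy.} The vectors $G_j=(B_{j\tau}-B_{(j-1)\tau})/\sqrt\tau$, $1\le j<m$, are independent and standard Gaussian. By (\ref{causal}), the law of $G_j$ given $(S,G_1,\dots,G_{j-1})$ depends on $S$ only through $S_{[0,j\tau]}$. Using $U$, the insider can therefore draw $G_j$ at time $j\tau$, so that $(S,G_1,\dots,G_{m-1})$ has the same law as in the signal.

The block $I_j=\{n: j\tau\le t_n<(j+1)\tau\}$ has total duration between $\tau-\delta$ and $\tau+\delta$. Let $c^2=(1-\theta)/(\tau+\delta)$. The insider does not trade on $I_0$. For $n\in I_j$, $j\geq 1$, he submits
$$
x_n=\frac{c\,\delta_n}{\Sigma_n}\,(G_j-\hat G_n),
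$$
where $\hat G_n$ and $\Sigma_nI$ are the mean and covariance of $G_j$ given the earlier flows of the block. This is a linear strategy of Kyle's type, with $G_j$ in place of the value.

Orders and flows are jointly Gaussian, $\Sigma_n$ is deterministic and $x_n$ is independent of $h_{n-1}$. With $e_n=c^2\delta_n/\Sigma_n$ (and $e_n=0$ on $I_0$) one has
$$
\operatorname{Var}x_n=\delta_ne_nI,\qquad\operatorname{Cov}(x_n,G_j)=c\delta_nI,\qquad\Sigma_{n+1}=\Sigma_n-\frac{c^2\delta_n}{1+e_n}
$$
within the block. Since $\Sigma$ starts from $1$, it stays above $\theta$, and $e_n\le2\delta_n\theta^{-3}$. The flows are independent with laws $\mathcal N(0,\delta_n(1+e_n)I)$, and
\begin{equation}\label{reg}
\E[x_n|h_n]=\frac{e_n}{1+e_n}\,y_n .
\end{equation}

2) \emph{Value of the purchases.} For $n\in I_j$, the vector $x_n-c\delta_nG_j$ is a linear function of the noise. Hence $\E[V\cdot x_n]=c\delta_n\E[V\cdot G_j]$ and
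$$
\sum_nk(t_n)\E[V\cdot x_n]=\E\Big[V\cdot\int_0^1\tilde k\,dB\Big].
$$
Here $\tilde k=c\tau^{-1/2}\sum_{n\in I_j}k(t_n)\delta_n$ on $[(j-1)\tau,j\tau)$ for $1\le j<m$, and $\tilde k=0$ on $[1-\tau,1]$. Outside this last interval $|\tilde k-k|\le C\theta$. Thus $\|\tilde k-k\|_{L^2}\le C\theta$, and by (\ref{CS}) the sum is at least $\W-C\theta$.

3) \emph{Cost of the purchases.} Let $L$ be the density of the law of $h_N$ with respect to its law without trade, and let $\E^0$ refer to the latter. For small $\theta$,
$$
\E^0[L^4]=\prod_n\big((1+e_n)^3(1-3e_n)\big)^{-d/2}\le\exp\Big(C\sum_ne_n^2\Big)\le C,
$$
because $\sum_ne_n^2\le4\delta\theta^{-6}\le4\theta^2$. H\"older's inequality gives $\|p_n\|_{3/2}\le C\Lambda$ under our strategy, which is therefore admissible. By (\ref{reg}),
$$
\sum_n|\E[p_n\cdot x_n]|\le\sum_ne_n\|p_n\|_{3/2}\|y_n\|_3\le C\Lambda\sqrt\delta\,\theta^{-3}\le C\theta .
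$$

4) \emph{The constraint.} Let $A$ be the event that some $|x_n|$ exceeds $\rho$. The insider stops trading for good just before the first such order. Since $\|x_n\|_6\le C\delta_n\theta^{-3/2}$, we have $\P(A)\le C\delta^5\theta^{-9}$. The profit changes by at most
$$
C\sum_n\|V-p_n\|_{3/2}\|x_n\|_6\,\P(A)^{1/6}\le C(1+\Lambda)\delta^{5/6}\theta^{-3}\le C\theta,
$$
where the norms refer to the unconstrained play.
\End

\subsection{Convergence}$ $

Proposition \ref{uniq} in Section 5 provides a continuous square integrable martingale $M$ on Wiener space, depending only on $k$ and on the law of $(S,V)$. Every signal satisfies
\begin{equation}\label{stab}
\E|\pi_t-M_t(B)|\le C\sqrt{\frac{\W-J}{1-t}},\qquad t<1 .
\end{equation}
We view the prices as a step process, equal to $\E V$ before $t_2$ and jumping to $p_n$ at time $t_{n+1}$.

\begin{pro}\label{main}$ $\\
Let $(x,R)$ be an $\eps$-equilibrium of $G_\Pi$, and take $\Lambda=\Lambda(R)$.\\
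1) $\W-\eps-C\theta\le\gamma(x,R)\le\W+C\delta$.\\
2) On an extension of the probability space there is a Brownian motion $B$ such that, for all $T<1$ and $a>0$,
$$
\P\Big(\max_{t_{n+1}\le T}|p_n-M_{t_{n+1}}(B)|\ge a\Big)\le\frac Ca\sqrt{\frac{\eps+\theta}{1-T}} .
$$
3) Along any sequence of $\eps$-equilibria with $\eps\to0$ and $\theta\to0$, the profits converge to $\W$ and the prices converge in law to $M$, uniformly on compact subsets of $[0,1)$. If $V$ is bounded, this applies to every sequence of equilibria with vanishing mesh.
\end{pro}
\Proof
Part 1) follows from Propositions \ref{up} and \ref{low}. Since $\delta\le\theta$, the signal of Proposition \ref{up} then satisfies $\W-J\le\eps+C\theta$. As $B$ is an $\F$-Brownian motion, $\pi-M(B)$ is an $\F$-martingale. Part 2) follows from (\ref{stab}) and Doob's maximal inequality. Part 3) follows because $M$ has continuous paths.
\End

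\subsection{Value known from the start}$ $

Assume $S_t=V$ for all $t$, and write $Z=\int_0^1k\,dB$. We use Brenier's theorem \cite{Br,Mc}: since the law of $Z$ has a density, there is a convex $\psi$ such that $\nabla\psi(Z)$ has the law of $V$, and this coupling maximizes $\E[V\cdot Z]$.

\begin{cor}\label{static}$ $\\
One has $\W=\E[\nabla\psi(Z)\cdot Z]$ and $M_t=\E[\nabla\psi(Z)|B_{[0,t]}]$. Along any sequence as in Proposition \ref{main}, 3),
$$
\E|V-M_1(B)|^2\to0\qquad\text{and}\qquad\E\max_n|p_n-M_{t_{n+1}}(B)|^2\to0 .
$$
\end{cor}
\Proof
Condition (\ref{causal}) is void here. So $V=\nabla\psi(Z)$, with the filtration of $B$, is an optimal signal, and (\ref{stab}) identifies $M$.

Consider the signals attached to the equilibria and fix $t<1$. The difference $\pi_t-M_t$ is bounded in $L^2$ and tends to $0$ in $L^1$, while $M_t$ has a fixed law. Hence $\E[V\cdot M_t]=\E[\pi_t\cdot M_t]\to\E|M_t|^2$. As $M_1$ has the law of $V$,
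$$
\E|V-M_t|^2\to\E|M_1|^2-\E|M_t|^2=\E|M_1-M_t|^2 .
$$
Letting $t\to1$ gives the first limit. The second follows from Doob's inequality, applied to $\E[V-M_1|\F_t]$.
\End

For $d=1$ and $k=1$, $\psi'$ is the quantile function of $V$ composed with the normal distribution function. Then $\W$ and the law of $(V,M)$ are those of Back's equilibrium \cite{B}. For Gaussian $V$ one recovers Kyle's price $\E V+\sqrt{\operatorname{Var}V}\,B_t$, without assuming linearity.

\subsection{Comments}$ $

The martingale of Corollary \ref{static} is the continuous martingale of maximal variation of De Meyer \cite{DM}. He obtained it as the limit price in zero-sum repeated exchange games, by bounding the variation of a martingale by a maximal covariance with a Gaussian variable; Gensbittel \cite{G} treats several dimensions. Proposition \ref{up} is a bound of the same nature. Resampling, a device familiar from decoupling theory \cite{KW}, replaces the embedding argument and handles any flow of information.

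The link between Kyle's continuous time model and optimal transport comes from \cite{BCEL}. A minimax property of the equilibrium price was found by Rochet and Vila \cite{RV}, in a one period model where the insider sees the noise.

The threshold $\Lambda=o(\delta^{-1/2})$ in Proposition \ref{low} is of the right order. For $d=1$ and a uniform partition, the rule $R_n=\Lambda y_n/\sqrt\delta$ holds the profit to $C/(\Lambda\sqrt\delta)$.

\section{Markov information}

In this section $S$ is a Markov chain on a finite set $\Omega$ with generator $q$, and $V=f(S_1)$. We regard $f$ as an $\Omega\times d$ matrix and put $f_t=e^{(1-t)q}f$. Laws $\zeta\in\Delta(\Omega)$ are row vectors, so $\zeta f_t$ is the expected value of $V$ when $S_t$ has law $\zeta$. We write $\W(\zeta)$ when $S_0$ has law $\zeta$. Constants may now depend on $q$ and $f$.

\subsection{Recursive formula}$ $

Define $w_{N+1}=0$ and
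\begin{equation}\label{RF}
w_n(\zeta)=\max\ \E\big[k(t_n)\,(\zeta'f_{t_n})\cdot z+w_{n+1}(\zeta'e^{\delta_nq})\big].
\end{equation}
The maximum is over the laws of pairs $(\zeta',z)$ with $\zeta'\in\Delta(\Omega)$, $\E\zeta'=\zeta$ and $z\sim\mathcal N(0,\delta_nI)$. These laws form a compact set. By induction $w_n$ is concave and upper semicontinuous, hence continuous on the simplex, and there is a Borel optimal policy.

\begin{pro}\label{rec}$ $\\
1) $0\le w_n\le C\sqrt{1-t_n}$.\\
2) $|w_1(\zeta)-\W(\zeta)|\le C\delta^{1/8}$ for all $\zeta$.
\end{pro}
\Proof
1) The choice $\zeta'=\zeta$ gives $w_n\ge0$. Under an optimal policy from stage $n$, the sequence $\zeta'_lf_{t_l}$ is a bounded martingale and each $z_l$ is independent of the past. So the total reward is $\E[(\zeta'_Nf_{t_N})\cdot\sum_{l\ge n}k(t_l)z_l]\le C\sqrt{1-t_n}$.

2) An optimal policy can be implemented by the usual splitting. When the current belief is $\zeta$ and $S_{t_n}=\omega$, draw $(\zeta',z)$ with density $\zeta'(\omega)/\zeta(\omega)$ with respect to the optimal law. Then $\zeta'$ is the posterior on $S_{t_n}$. Interpolating the successive $z$ as in Proposition \ref{up} gives a signal with score at least $w_1(\zeta)-C\delta$.

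Conversely, take the strategy of Proposition \ref{low} for $\Lambda=\max_\omega|f(\omega)|$, together with its Bayesian rule. Let $\zeta'_n$ be the law of $S_{t_n}$ given $h_n$, so that $p_n=\zeta'_nf_{t_n}$. Given $h_{n-1}$, the pair $(\zeta'_n,z_n)$ is feasible in (\ref{RF}) at the current belief. By (\ref{loss}), $w_1(\zeta)$ is at least the profit, hence at least $\W(\zeta)-C\delta^{1/8}$.
\End

As in De Meyer \cite{DM96}, the recursion is simpler after conjugation. For $\xi\in\R^\Omega$ let
$$
u_\Pi(t_n,\xi)=\max_\zeta\,[w_n(\zeta)+\zeta\xi].
$$
This function is nondecreasing in $\xi$ and $1$-Lipschitz for the sup norm. Writing $\max\xi$ for the largest coordinate,
\begin{equation}\label{term}
0\le u_\Pi(t_n,\xi)-\max\xi\le C\sqrt{1-t_n}.
\end{equation}

\begin{pro}$ $\\
With $z\sim\mathcal N(0,\delta_nI)$,
\begin{equation}\label{RF2}
u_\Pi(t_n,\xi)=\E\,\inf\big\{u_\Pi(t_{n+1},\xi')\ :\ e^{\delta_nq}\xi'\ge\xi+k(t_n)f_{t_n}z\big\}.
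\end{equation}
\end{pro}
\Proof
Maximizing over $\zeta$ removes the constraint on $\E\zeta'$. Thus $u_\Pi(t_n,\xi)$ is the expectation of $\max_{\zeta'}[\zeta'\eta+w_{n+1}(\zeta'e^{\delta_nq})]$, where $\eta=\xi+k(t_n)f_{t_n}z$. By Fenchel duality and the minimax theorem, this maximum equals
$$
\inf_{\xi'}\big[u_\Pi(t_{n+1},\xi')+\max(\eta-e^{\delta_nq}\xi')\big].
$$
Adding the same number to all coordinates of $\xi'$ leaves the bracket unchanged, so the infimum is the one in (\ref{RF2}).
\End

\subsection{Main equation}$ $

Put $\LL u=\partial_tu-(q\xi)\cdot\nabla u+\frac12k(t)^2\tr(f_t^\top D^2u\,f_t)$. The main equation, on $[0,1)\times\R^\Omega$, is
\begin{equation}\label{ME}
\min\Big\{\LL u,\ \min_\omega\partial_\omega u\Big\}=0,\qquad u(1,\xi)=\max\xi .
\end{equation}

\begin{defi}
An upper semicontinuous $u$ is a subsolution if $\min\{\LL\psi,\min_\omega\partial_\omega\psi\}\ge0$ at every local maximum in $[0,1)\times\R^\Omega$ of $u-\psi$, with $\psi$ smooth. Supersolutions are lower semicontinuous and satisfy the reverse inequality at local minima. A viscosity solution is both, and meets the terminal condition.
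\end{defi}

Let $u^*$ and $u_*$ be the upper and lower limits of $u_\Pi(t_n,\xi')$ as $\delta\to0$ and $(t_n,\xi')\to(t,\xi)$. By (\ref{term}), both meet the terminal condition and lie at bounded distance from $\max\xi$. We follow the scheme of \cite[Section 3.1]{S} and of Barles and Souganidis \cite{BS}.

\begin{pro}$ $\\
$u^*$ is a subsolution and $u_*$ is a supersolution of (\ref{ME}).
\end{pro}
\Proof
We may assume that the extremum at $(\bar t,\bar\xi)$ is strict and that $\psi$ has bounded derivatives. There are then partitions with $\delta\to0$ and points $(t_n,\xi)\to(\bar t,\bar\xi)$ at which $u_\Pi-\psi$ is extremal among the grid points of a fixed neighborhood. Shift $\psi$ by a bounded constant so that this extremum is $0$. With $\eta=\xi+k(t_n)f_{t_n}z$, Taylor's formula gives
\begin{equation}\label{Tay}
\E\,\psi(t_{n+1},e^{-\delta_nq}\eta)=\psi(t_n,\xi)+\delta_n\LL\psi(\bar t,\bar\xi)+o(\delta_n).
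\end{equation}
For any fixed $a>0$, the event $|\eta-\bar\xi|>a$ contributes $o(\delta_n)$ to (\ref{RF2}) and to (\ref{Tay}), by the Gaussian tail bound and linear growth.

At a maximum of $u^*-\psi$, monotonicity of $u^*$ gives $\partial_\omega\psi\ge0$. Taking $\xi'=e^{-\delta_nq}\eta$ in (\ref{RF2}) and using (\ref{Tay}) gives $\LL\psi\ge0$.

At a minimum of $u_*-\psi$, assume that all $\partial_\omega\psi(\bar t,\bar\xi)$ are positive. Fix a small $a>0$. We claim that, for $|\eta-\bar\xi|\le a$, $l\ge0$ and $\delta$ small,
$$
u_\Pi\big(t_{n+1},e^{-\delta_nq}(\eta+l)\big)\ge\psi(t_{n+1},e^{-\delta_nq}\eta).
$$
For $|l|\le a$ this holds with a margin $c|l|$, $c>0$, because locally $u_\Pi\ge\psi$ and the gradient of $\psi$ is positive. For $|l|\ge A$, with $A$ large, it holds because the left side is at least $\max(\eta+l)$, the matrix $e^{\delta_nq}$ being stochastic. For $a\le|l|\le A$, monotonicity and the Lipschitz bound show that the left side is at least its value at $al/|l|$ minus $CA\delta$. The margin $ca$ absorbs this loss.

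The claim, (\ref{RF2}) and (\ref{Tay}) give $\LL\psi\le0$.
\End

\subsection{Convergence}$ $

\begin{pro}$ $\\
Equation (\ref{ME}) has a unique viscosity solution $u$ at bounded distance from $\max\xi$. The functions $u_\Pi$ converge locally uniformly to $u$, and the limit of the equilibrium profits is
$$
\W(\zeta)=\inf_\xi\,[u(0,\xi)-\zeta\xi].
$$
\end{pro}
\Proof
Let $u^1$ be a subsolution and $u^2$ a supersolution, both at bounded distance from $\max\xi$ and meeting the terminal condition. We show that $u^1\le u^2$.

Let $\bar\zeta$ be the uniform law and $\ell(t,\xi)=\bar\zeta e^{tq}\xi$. Then $\LL\ell=0$, $\ell\le\max\xi$, and the $\partial_\omega\ell$ are bounded below by a positive constant. For $K$ large, $\chi=e^{K(1-t)}(1+|\xi|^2)^{1/2}$ satisfies $\LL\chi\le0$ and has a bounded gradient. Given $\lambda\in(0,1)$ and $\alpha>0$ small enough,
$$
\tilde u=(1-\lambda)u^1+\lambda\ell-\lambda(1-t)-\alpha\chi
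$$
is thus a subsolution for which both terms in (\ref{ME}) exceed some $c>0$. The difference $\tilde u-u^2$ is nonpositive at $t=1$ and tends to $-\infty$ as $|\xi|\to\infty$.

Suppose that its maximum is positive. Maximize $\tilde u(t,\xi)-u^2(t',\xi')-\Delta/(2\beta)$, where $\Delta=|t-t'|^2+|\xi-\xi'|^2$. As $\beta\to0$ one has $\Delta/\beta\to0$ and eventually $t,t'<1$. The theorem on sums \cite[Theorem 3.2]{CIL} gives limiting jets of $\tilde u$ and $u^2$ with the same first order part, and with second order parts satisfying
$$
Y[v,v]-Y'[v',v']\le3|v-v'|^2/\beta\qquad\text{for all }v,v'.
$$
The common $\xi$-gradient has positive coordinates, so the jet of $u^2$ has $\LL\le0$. The jet of $\tilde u$ has $\LL\ge c$. Since $q\xi$ and $k(t)f_t$ are Lipschitz, subtracting gives $c\le C\Delta/\beta$, a contradiction.

Letting $\alpha\to0$ and then $\lambda\to0$ yields $u^1\le u^2$. This proves uniqueness, and also $u^*=u_*$, hence convergence. By Proposition \ref{rec}, $\W$ is concave and continuous, and $u(0,\xi)=\max_\zeta[\W(\zeta)+\zeta\xi]$. Fenchel duality gives the last formula.
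\End

\subsection{Existence of equilibria}$ $

The next argument adapts the use of public randomization by Nowak and Raghavan \cite{NR} and by Harris, Reny and Robson \cite{HRR}.

\begin{pro}\label{exist}$ $\\
If $X$ is compact, every game $G_\Pi$ has an equilibrium.
\end{pro}
\Proof
We construct backwards bounded correspondences $E_n$ from $\Delta(\Omega)$ to $\R^\Omega$, with nonempty convex values and closed graph, starting from $E_{N+1}=\{0\}$.

Let $g$ be the density of $z_n$. Given $\zeta$ and $\alpha\in\Delta(X)^\Omega$, let $\zeta^\alpha(y)$ be the posterior, proportional to $\zeta(\omega)\int g(y-x)\alpha_\omega(dx)$. Let $\mathcal B$ be a closed ball of $L^\infty(\R^d;\R^\Omega)$ containing all functions with values in the range of $E_{n+1}$. We give it the weak$^*$ topology, for which it is compact and metrizable. For $b\in\mathcal B$ put
$$
\Gamma_\omega(x)=\int\Big[k(t_n)\big(f_{t_n}(\omega)-\zeta^\alpha(y)f_{t_n}\big)\cdot x+\big(e^{\delta_nq}b(y)\big)_\omega\Big]g(y-x)\,dy .
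$$
Call $(\alpha,b)$ a solution at $\zeta$ if:\\
i) each $\alpha_\omega$ is carried by the maximizers of $\Gamma_\omega$ on $X$,\\
ii) $b(y)\in E_{n+1}(\zeta^\alpha(y)e^{\delta_nq})$ for almost every $y$.\\
Its outcome is the vector $(\max_X\Gamma_\omega)_\omega$.

For each $y$, $\zeta^\alpha(y)$ is continuous in $(\zeta,\alpha)$, and $x\mapsto g(\cdot-x)$ is continuous in $L^1$. So $\Gamma_\omega$ is jointly continuous in $(x,\zeta,\alpha,b)$.

The functions $b$ satisfying ii) form a convex set, nonempty by measurable selection. Condition ii) is closed in $(\zeta,\alpha,b)$. Indeed it says that, for each rational $v\in\R^\Omega$ and each bounded Borel set $D$, the integral $\int_Dv\cdot b$ is at most the integral over $D$ of the support function of $E_{n+1}(\zeta^\alpha(y)e^{\delta_nq})$ at $v$. This support function is upper semicontinuous in $(\zeta,\alpha)$, and Fatou's lemma applies.

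By the Kakutani--Fan--Glicksberg theorem there is a solution at each $\zeta$, and the graph of the solutions is compact. We let $E_n(\zeta)$ be the convex hull of their outcomes.

The equilibrium uses a public state $(\zeta,e)$ with $e\in E_n(\zeta)$. The variable $\varpi_{n-1}$ selects among $|\Omega|+1$ solutions whose outcomes average to $e$. These are chosen as Borel functions of $(\zeta,e)$, with jointly Borel versions of $b$ satisfying ii) everywhere. The insider plays $\alpha_{S_{t_n}}$, the price is $\zeta^\alpha(y_n)f_{t_n}$, and the next public state is $(\zeta^\alpha(y_n)e^{\delta_nq},b(y_n))$.

By forward induction $\zeta$ is the law of $S_{t_n}$ given $h_{n-1}$, so the rule is Bayesian. By backward induction and i), the insider's best continuation profit in state $\omega$, before $\varpi_{n-1}$ is drawn, is $e_\omega$, and the prescribed strategy attains it.
\End

\section{Uniqueness in the auxiliary problem}

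We return to a general process $S$. The score is linear in the law of the signal, so uniqueness does not come from strict concavity. The idea is that, if two good signals had different prices, a trader knowing which of them is in force could profit from the difference almost unnoticed.

\begin{pro}\label{two}$ $\\
Consider two signals, with scores $J^1,J^2$ and prices $\pi^1,\pi^2$, and fix $t<1$. Realize $(S^1,\pi^1_t,B)$ and $(S^2,\pi^2_t,B)$ with the same $B$, conditionally independently given $B$. Then, with $D=\W-(J^1+J^2)/2$,
$$
\E|\pi^1_t-\pi^2_t|\le C\sqrt{D/(1-t)} .
$$
\end{pro}
\Proof
The pair $(\pi^2_t,B_{[0,t]})$ is independent of the increments of $B$ after $t$. So, as far as the law of $(S^1,\pi^1_t,\pi^2_t,B)$ is concerned, $\pi^2_t$ is a function of $B_{[0,t]}$ and of an independent uniform variable. The same holds with the indices exchanged.

Let $v$ be a unit vector, Borel function of $(\pi^1_t,\pi^2_t)$, with $v\cdot(\pi^1_t-\pi^2_t)=|\pi^1_t-\pi^2_t|$. For $i=1,2$ we obtain:\\
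a) $(v,B_{[0,t]})$ is independent of the increments of $B$ after $t$,\\
b) $\E[v\cdot V^i]=\E[v\cdot\pi^i_t]$,\\
c) for $r\ge t$, $(v,B_{[0,r]})$ is conditionally independent of $S^i$ given $S^i_{[0,r]}$.

Let $s$ be an independent fair sign. Put $S=S^1$ if $s=1$ and $S=S^2$ otherwise. Then $S$ has the right law and is independent of $s$. For $a\in(0,1]$ let
$$
Y_r=B_r+s\,a\,v\,(r-t)^+ .
$$
Let $\F'_r$ be generated by $Y_{[0,r]}$ and, when $r\ge t$, by $v$. By a) and Bayes' formula, for $r\ge t$,
$$
m_r=\E[s|\F'_r]=\tanh\big(a\,v\cdot(Y_r-Y_t)\big),\qquad\|m_r\|_2\le2a .
$$
The innovation process $B'_r=Y_r-a\,v\int_t^{t\vee r}m_{r'}\,dr'$ is a continuous $\F'$-martingale with the same bracket as $B$. By L\'evy's theorem it is an $\F'$-Brownian motion.

Conditionally on $s$, property (\ref{causal}) holds for $\F'$: use c) if $r\ge t$, and the causality of the two signals if $r<t$. Since $s$ is independent of $S$, it also holds unconditionally. So $(S,\F',B')$ is a signal.

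Put $\kappa=\int_t^1k$. Using b), the score of this signal satisfies
\begin{align*}
\W\ge J'&=\frac{J^1+J^2}2+a\kappa\,\E[s\,v\cdot V]-a\,\E\Big[v\cdot V\int_t^1k(r)m_r\,dr\Big]\\
&\ge\W-D+\frac{a\kappa}2\,\E|\pi^1_t-\pi^2_t|-2a^2\kappa\|V\|_2 .
\end{align*}
Therefore $\E|\pi^1_t-\pi^2_t|\le2D/(a\kappa)+4a\|V\|_2$. If $0<D\le\kappa$ take $a=\sqrt{D/\kappa}$. If $D=0$ let $a\to0$. If $D>\kappa$ use the trivial bound $2\|V\|_2$. Finally $\kappa\ge(1-t)\min k$.
\End

\begin{pro}\label{uniq}$ $\\
There is a unique continuous square integrable martingale $M$ on Wiener space such that (\ref{stab}) holds for every signal.
\end{pro}
\Proof
Take signals with scores $J^m\to\W$, and let
$$
M^m_t(B)=\E[\pi^m_t|B]=\E[V^m|B_{[0,t]}].
$$
These are martingales on Wiener space, bounded in $L^2$ by $\|V\|_2$.

Apply Proposition \ref{two} to the signals $m$ and $l$, and condition on $B$. By Jensen's inequality, $(M^m_t)_m$ is a Cauchy sequence in $L^1$ for each $t<1$. The limit $M$ is a Brownian martingale bounded in $L^2$, so it has a continuous version on $[0,1]$.

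Now apply Proposition \ref{two} to an arbitrary signal and to the signal $m$, and condition on $(\pi_t,B)$. This gives
$$
\E|\pi_t-M^m_t(B)|\le C\sqrt{(2\W-J-J^m)/(1-t)},
$$
and (\ref{stab}) follows as $m\to\infty$. Uniqueness is obtained by applying (\ref{stab}) along the maximizing sequence.
\End

\section{Concluding comments and extensions}

The proof uses only Bayesian pricing and the ex ante optimality of the insider. This is why mixed strategies, path dependent rules and approximate equilibria are all covered.

The results concern profits and prices. The Brownian motion of Proposition \ref{main} is built from resampled noise, and we do not claim that the order flow converges to it. Some nondegeneracy would be needed for that, since any orders are optimal when $V$ is constant.

Formula (\ref{RF}) is a splitting problem on beliefs, of the kind which arises for Markov games with one informed player in Cardaliaguet, Rainer, Rosenberg and Vieille \cite{CRRV}. There the reward depends on the current belief. Here it comes from the movement of the belief, which explains the diffusion term in (\ref{ME}).

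Three questions are left open:\\
whether the bound on $\Lambda$ holds automatically in equilibrium when $V$ is unbounded, in particular Gaussian;\\
whether Proposition \ref{exist} extends to unbounded orders and general information, without public randomization;\\
what the limit is with several insiders, where (\ref{loss}) controls only the sum of the profits.

\end{document}
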